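\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Rq}[Th]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scri}{\mathcal{I}^+}
\newcommand{\D}{\mathcal{D}}
\newcommand{\gh}{\widehat{g}}
\newcommand{\gt}{\widetilde{g}}
\newcommand{\sbar}{\overline{\sigma}}

\title{Nonlinear stability of Kerr spacetimes for the massless\\ Einstein--Vlasov system away from the trapped set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider small, compactly supported perturbations of an arbitrary subextremal Kerr black hole as a solution to the massless Einstein--Vlasov system, with no symmetry assumption. We prove that the spacetime converges to a nearby Kerr solution, provided that no particle starts in a certain neighborhood of the trapped directions. For data of size $\epsilon$, this neighborhood has measure $O(\epsilon^c)$. The particles may fall into the black hole or escape to null infinity. The main step is to show that the late part of the spacetime also arises from small asymptotically flat vacuum data, to which the stability theorem of Hintz applies. These data are obtained by gluing to Kerr along null infinity and solving the Einstein equations backwards in time. Particles lying on the trapped set itself are not covered.
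\end{abstract}

\tableofcontents

\section{Introduction and preliminaries}

This article is concerned with the stability of Kerr black holes for the massless Einstein--Vlasov system
\begin{equation}\label{EV}
\Ric(g)=\mathbb{T}[f],\qquad \T_g(f)=0 .
\end{equation}
Here $f\geq0$ is the density of a gas of particles moving along the null geodesics of $g$, $\T_g$ is the Liouville vector field, and $\mathbb{T}[f]$ is the trace-free energy-momentum tensor. This problem motivates the decay estimates for Vlasov fields on a fixed black hole obtained in \cite{ABJ,B,BV}. For the coupled system, stability was known for Schwarzschild under spherically symmetric perturbations \cite{VR}. We remove the symmetry assumption and treat all subextremal angular momenta, at the price of a condition on the support of $f$. We first fix the notation needed to state Theorem \ref{theorem}.

\subsection{The Kerr spacetimes}

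Let $g_b$ be the Kerr metric with parameters $b=(M,a)\in\R_+^*\times\R^3$, $|a|<M$, and horizon radius $r_+(b)$. We fix once and for all $b_0=(M_0,a_0)$. As in \cite{H}, we use stationary coordinates $(t,x)$, with $x=r\omega$ and $\omega\in\Sp$, which are regular across the future event horizon. The differential $\dr t$ is timelike, and $(t,r,\omega)$ are the Boyer--Lindquist coordinates for large $r$. The hypersurface $\{r=M_0\}$ is spacelike and lies inside the black hole. We set
$$\Sigma:=\{t=0,\ r\geq M_0\}$$
and denote by $(\gamma_b,k_b)$ the data induced by $g_b$ on $\Sigma$.

The perturbation will be supported in $\{r\leq R\}$, where $R>M_0$ is arbitrary. We fix $R_1>R$ so large that every null geodesic of $g_{b_0}$ meeting $\{r=R_1\}$ with $\dr r/\dr t\geq0$ escapes to infinity.

Let $r^*$ be the tortoise coordinate and $\rho:=1/r$. In outgoing Kerr coordinates, the metric $\gh_0:=\rho^2g_{b_0}$ extends analytically across $\scri=\{\rho=0\}$ to small negative values of $\rho$. We fix a hyperboloidal time function $\tau=t-\vartheta(r)$ such that
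\begin{itemize}
\item $\vartheta=0$ for $r\leq R_1$, $\vartheta>0$ for $r>R_1$, and $\vartheta=r^*+\kappa/r$ for large $r$,
\item $\dr\tau$ is timelike for $\gh_0$, up to and slightly beyond $\scri$.
\end{itemize}
This is possible for $\kappa$ large and a suitable additive constant in $r^*$. Near $\scri$,
\begin{equation}\label{nearscri}
\gh_0^{-1}(\dr\rho,\dr\rho)=O(\rho^2),\qquad \gh_0^{-1}(\dr\rho,\dr\tau)=1+O(\rho).
\end{equation}
Norms of conformally rescaled quantities are taken in the coordinates $(\tau,\rho,\omega)$, where $\omega$ stands for the outgoing Kerr angles when $r$ is large.

\subsection{Vlasov fields in the cotangent formulation}

The function $f$ is defined on the bundle $\mathcal{P}\subset T^\star\mathcal{M}$ of future null covectors, and
$$\mathbb{T}[f]_{\mu\nu}=\int_{\mathcal{P}_x}f\,v_\mu v_\nu\,\dr\mu_{\mathcal{P}_x},$$
the factor $8\pi$ being included in the measure. It is convenient to integrate out the energy of the particles by setting
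$$F(x,v):=\int_0^{\infty}f(x,\lambda v)\lambda^3\,\dr\lambda .$$
This function is homogeneous of degree $-4$ and satisfies $\T_g(F)=0$. Moreover, $\mathbb{T}[f]$ is the integral of $Fv_\mu v_\nu$ over the sphere of null directions. Hence $(g,F)$ solves a closed system, and $f$ is recovered by transport.

Over $\Sigma$, we identify $\mathcal{P}$ with $T^\star\Sigma\setminus0$ and view $F_0:=F|_\Sigma$ as a function on the Euclidean unit sphere bundle $S^\star\Sigma$. Every smooth $F_0$ comes from an $f_0$ supported in $\{1\leq|v|\leq2\}$, so the usual local existence and uniqueness theory applies \cite{CB,Ri,JTV}.

Each $z\in S^\star\Sigma$ over $\{r\leq R\}$ determines a future directed null geodesic of $g_{b_0}$. For $T\geq0$, we define
$$K_T:=\big\{z\ :\ \text{this geodesic reaches $\{r=M_0\}$ or $\{r=R_1\}$ at a time $t\leq T$}\big\}.$$
The directions belonging to no $K_T$ are called trapped. They form a closed set of measure zero, and every compact set disjoint from it is contained in some $K_T$.

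\subsection{Statement of the main result}

\begin{Th}\label{theorem}
Let $b_0$ be subextremal and $R>M_0$. There exist $N\in\mathbb{N}$ and $A>0$ such that the following holds for every $T\geq0$. Let $(\gamma,k,f_0)$ be initial data for \eqref{EV} on $\Sigma$, satisfying the constraint equations, with $\gamma$, $k$, $F_0$ smooth. Assume that
\begin{enumerate}
\item[(H1)] $(\gamma,k,f_0)=(\gamma_{b_0},k_{b_0},0)$ for $r\geq R$,
\item[(H2)] $f_0$ is supported in the cone over $K_T$,
\item[(H3)] $\epsilon:=\|\gamma-\gamma_{b_0}\|_{H^N(\Sigma)}+\|k-k_{b_0}\|_{H^N(\Sigma)}+\|F_0\|_{H^N(S^\star\Sigma)}\leq e^{-A(1+T)}$.
\end{enumerate}
Then the maximal development $(\mathcal{M},g,f)$ has the following properties.
\begin{itemize}
\item \emph{Exit of the particles.} It contains a spacelike hypersurface $\mathcal{H}$ running from the interior of the black hole to $\scri$, on which $f=0$. Up to $\mathcal{H}$, the metric has a smooth conformal extension to $\scri$, close to that of $g_{b_0}$.
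\item \emph{Reduction to vacuum.} There are vacuum data which, after a constant rescaling, satisfy the hypotheses of Theorem \ref{Hintz} below, and whose development $\mathcal{M}'$ contains a copy of $\mathcal{H}$. The whole future of $\mathcal{H}$ in $\mathcal{M}'$ embeds isometrically in $\mathcal{M}$.
\item \emph{Convergence to Kerr.} There exist subextremal parameters $b$ close to $b_0$, a radius $r_\flat<r_+(b)$ and $\epsilon_*>0$ with the following property. For every $\theta<1$, $\mathcal{M}$ contains a region $\{t\geq t_\theta,\ r_\flat\leq r\leq\theta t\}$ on which
\begin{equation}\label{decay}
|g-g_b|\lesssim\begin{cases} r^{-1}(r/t)^{2+\epsilon_*}&\text{if } r\leq t/4,\\ t^{-1}\log t&\text{if } t/4\leq r\leq 3t/4,\\ r^{-1}&\text{if } r\geq 3t/4.\end{cases}
\end{equation}
On sets of bounded $r$, the derivatives of $g-g_b$ are also $O(t^{-2-\epsilon_*})$.
\end{itemize}
\end{Th}

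The dependence of (H3) on $T$ shows that the forbidden set shrinks with the size of the data.

\begin{Cor}\label{cor}
There exist $c,\epsilon_0>0$ and, for $0<\epsilon\leq\epsilon_0$, a set $\mathcal{B}_\epsilon\subset S^\star\Sigma$ of measure at most $\epsilon^c$, with the following property. The conclusions of Theorem \ref{theorem} hold for all data of size at most $\epsilon$ which satisfy (H1) and have no particle in $\mathcal{B}_\epsilon$.
\end{Cor}

\begin{Rq}
Theorem \ref{theorem} falls short of the full stability conjecture for \eqref{EV} in two respects. The data are exactly Kerr outside a compact set. More importantly, (H2) excludes the trapped directions. If $F_0$ does not vanish there, some matter stays near the photon region for all times, and our reduction to vacuum does not apply. We prove nothing in that case beyond the times of order $\log(1/\epsilon)$ covered by Proposition \ref{exit}.
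\end{Rq}

\begin{Rq}
No assumption is made on the support of $f_0$ in $|v|$. Data with any prescribed small $F_0$ supported in $\{r<R\}$ can be produced by the method of \cite{CD}. One solves the constraints on an annulus $\{r'<r<R\}$ with $r'<M_0$, modulo a finite dimensional space of errors supported in $\{r<M_0\}$, and then restricts to $\Sigma$.
\end{Rq}

\begin{Rq}
The part of the future development $\mathcal{M}'$ which is not shared with $\mathcal{M}$ lies in the far region, and the retarded time is bounded above on it. The late time description of null infinity and of the event horizon in \cite{H} therefore carries over to $\mathcal{M}$.
\end{Rq}

\subsection{The vacuum stability theorem}

We use the following result as a black box. It is Theorem 1.1 of the preprint \cite{H}, for the class of data described after that theorem, with index set $\{(2,0),(3,0)\}$ and $\epsilon_0=1/8$. Tensors are expressed in Cartesian components.

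\begin{Th}[Hintz]\label{Hintz}
There exist $d\in\mathbb{N}$ and $\eta_0>0$ with the following property. Let $(\gamma,k)$ be smooth vacuum data on $\Sigma$ of the form
$$\gamma-\gamma_{b_0}=\frac{\gamma^{(2)}(\omega)}{r^2}+\frac{\gamma^{(3)}(\omega)}{r^3}+\gamma^\flat,\qquad k-k_{b_0}=\frac{k^{(3)}(\omega)}{r^3}+\frac{k^{(4)}(\omega)}{r^4}+k^\flat .$$
Assume that the four coefficients are smooth, with $H^d(\Sp)$ norms at most $\eta_0$, and that
$$\big\|r^{3+\frac18}(r\partial_x)^{\leq j}\gamma^\flat\big\|_{L^2(\frac{\dr r}{r}\dr\omega)}+\big\|r^{4+\frac18}(r\partial_x)^{\leq j}k^\flat\big\|_{L^2(\frac{\dr r}{r}\dr\omega)}$$
is finite for all $j$ and at most $\eta_0$ for $j=d$. Then the maximal development contains a region $\{t\geq0,\ r\geq M_0\}$ on which \eqref{decay} holds for large $t$, for some $\epsilon_*>0$ and some subextremal $b$ close to $b_0$. On sets of bounded $r$, the derivatives of $g-g_b$ are also $O(t^{-2-\epsilon_*})$.
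\end{Th}

\subsection{Earlier work and method}

On a fixed background, Andersson--Blue--Joudioux \cite{ABJ} proved an integrated decay estimate on very slowly rotating Kerr. Bigorgne \cite{B} obtained superpolynomial energy and pointwise decay on Schwarzschild, and Bigorgne--Velozo Ruiz \cite{BV} controlled the first order derivatives of $\mathbb{T}[f]$. Reissner--Nordstr\"om spacetimes are treated in \cite{W}.

For the system \eqref{EV}, the stability of Minkowski space is known \cite{Da,Ta,BFJST,JTV}. The closest earlier result for black holes is the theorem of Velozo Ruiz \cite{VR}, which allows trapped particles but requires spherical symmetry. In vacuum, stability was proved for Schwarzschild in \cite{DHRT}, for slowly rotating Kerr in \cite{KS,GKS}, and in the full subextremal range by Hintz \cite{H} and Szeftel \cite{Sz}. To our knowledge, Theorem \ref{theorem} is the first stability result for an asymptotically flat black hole outside symmetry in which self-gravitating Vlasov matter is radiated to null infinity.

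If all the particles fell into the black hole, the result would follow from Cauchy stability and Theorem \ref{Hintz}. Escaping particles, however, are present on every Cauchy hypersurface, so the vacuum theorem cannot be applied at any later time. They only disappear in retarded time, a feature already exploited in \cite{Da,Ta}. Our proof has three steps.
\begin{enumerate}
\item We follow the solution up to and across $\scri$ until all the particles have left. For this we use Friedrich's conformal method \cite{Fr}, which was adapted to Vlasov matter in \cite{JTV}.
\item We discard the past of the solution and replace the matter by a burst of gravitational radiation. The burst is chosen so that, before it, the expansion of the metric at $\scri$ agrees with that of a Kerr metric up to $O(r^{-4})$. This is an analogue at $\scri$ of characteristic gluing \cite{ACR,CC}.
\item We correct this approximate solution by solving the vacuum equations backwards from infinity, in the spirit of \cite{DHR,LS}. We obtain Cauchy data equal to Kerr data up to $O(r^{-13/4})$.
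\end{enumerate}
The matching in the second step cannot be pushed further in general, since the coefficient of $r^{-4}$ contains the conserved Newman--Penrose constants \cite{NP}. It is therefore essential that Theorem \ref{Hintz} accepts remainders of size $r^{-3-\epsilon_0}$.

\subsection{Structure of the paper}

The three steps are carried out in Sections \ref{sec2}, \ref{sec3} and \ref{sec4}. Theorem \ref{theorem} is proved in Section \ref{sec5}, and Corollary \ref{cor} in the appendix. Implicit constants may depend on $b_0$, $R$ and the number of derivatives involved. Those in Sections \ref{sec2}--\ref{sec4} never depend on $T$.

\section{Evolution up to the exit of the particles}\label{sec2}

The purpose of this section is to prove the following result.

\begin{Pro}\label{exit}
There exists $L_0>0$ such that, for all $n\in\mathbb{N}$ and $L>0$, one can choose $N$ and $A$ with the following property. Assume (H1) and (H3), and let $T_1:=T+L_0+L+1$. Then $\mathcal{M}$ contains a region $\{0\leq\tau\leq T_1,\ 0<\rho\leq1/M_0\}$ on which $\rho^2g$ is smooth up to $\rho=0$ and
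$$\|\rho^2g-\gh_0\|_{C^n}\leq\epsilon^{1/2}.$$
If (H2) holds as well, then $f=0$ in this region for $\tau\geq T+L_0$.
\end{Pro}

By (H1), we may attach to $\Sigma$ the region $\{t\geq0,\ \tau\leq0\}$ of the Kerr spacetime. We thus consider the data as given on $\{\tau=0\}$, where they are exactly Kerr for $\rho\leq1/R$.

\subsection{The reduced conformal system}

Let $(g,F)$ solve \eqref{EV} and let $\gh=\Xi^2g$ with $\Xi>0$. Then $F$ also solves the Vlasov equation of $\gh$, and its energy-momentum tensor for $\gh$ is $\widehat{\mathbb{T}}=\Xi^{-2}\mathbb{T}$. Let $\mathsf{L}$ be the Schouten tensor of $\gh$, $\mathsf{W}$ its Weyl tensor divided by $\Xi$, and $\mathsf{s}$ the Friedrich scalar. We write $\Phi:=(\Xi,\mathsf{s},\mathsf{L},\mathsf{W})$ and denote by $\nabla$ the connection of $\gh$. The conformal field equations include
\begin{equation}\label{cfe}
\nabla_a\nabla_b\Xi=-\Xi\,\mathsf{L}_{ab}+\mathsf{s}\,\gh_{ab}+\tfrac12\Xi^3\,\widehat{\mathbb{T}}_{ab},\qquad \nabla^a\Xi\,\nabla_a\Xi=2\,\Xi\,\mathsf{s},\qquad \mathrm{Riem}(\gh)=\Xi\,\mathsf{W}+\mathsf{L}\wedge\gh,
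\end{equation}
where $\wedge$ is the Kulkarni--Nomizu product. By \cite{CHV}, which extends the vacuum computation of \cite{Pa}, they imply wave equations
\begin{equation}\label{wave}
\Box_{\gh}\Phi=\mathcal{Q}\big(\Phi,\nabla\Phi,\nabla^{\leq2}\mathrm{Scal}(\gh),\nabla^{\leq2}\widehat{\mathbb{T}}\big).
\end{equation}
Here $\mathcal{Q}$ is a polynomial with contractions by $\gh$. In particular, no negative power of $\Xi$ appears.

To avoid a loss of derivatives in $\nabla^2\widehat{\mathbb{T}}$, we follow \cite{JTV} and add the first derivatives of $F$ to the unknowns. Let $H_a$ be the horizontal lifts for $\gh$, let $V_{ab}=v_a\partial_{v^b}-v_b\partial_{v^a}$, and set $\mathbf{F}:=(F,H_aF,V_{ab}F)$. We have $\T_{\gh}=v^aH_a$. The commutator $[H_a,H_b]$ is a combination of the $V_{cd}$ with curvature coefficients, and $[V_{ab},\T_{\gh}]$ is a combination of the $H_c$. We express the curvature by \eqref{cfe}, and use homogeneity to restrict to directions $n\in\Sp$. We obtain a linear transport system
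\begin{equation}\label{transport}
\partial_\tau\mathbf{F}+Y(\gh,\partial\gh,n)\cdot\partial_{\rho,\omega,n}\mathbf{F}=\mathcal{A}(\gh,\partial\gh,\Phi,n)\,\mathbf{F}.
\end{equation}
Its coefficients are smooth as long as $\dr\tau$ is timelike. Since $\nabla_c\widehat{\mathbb{T}}_{ab}$ is the average of $(H_cF)v_av_b$, both $\widehat{\mathbb{T}}$ and $\nabla\widehat{\mathbb{T}}$ are moments of $\mathbf{F}$. Hence \eqref{wave} involves only one derivative of $\mathbf{F}$.

We impose two gauge conditions: $\mathrm{Scal}(\gh)=\mathrm{Scal}(\gh_0)$, and the identity is a wave map from $\gh$ to $\gh_0$. The relation $\Ric(\gh)=2\mathsf{L}+\frac16\mathrm{Scal}(\gh)\gh$ then becomes
\begin{equation}\label{metric}
\gh^{\alpha\beta}\partial_\alpha\partial_\beta\gh=\mathcal{G}(\gh,\partial\gh,\mathsf{L}).
\end{equation}
We call \eqref{wave}--\eqref{metric}, with $\mathrm{Scal}(\gh)$ replaced by $\mathrm{Scal}(\gh_0)$, the \emph{reduced system}. Its coefficients do not depend on $\tau$. The Kerr metric gives a stationary solution $(\gh_0,\Phi_0,0)$, with $\Xi_0=\rho$, on both sides of $\scri$.

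Any solution of \eqref{EV} can locally be put in this gauge. Indeed, the two conditions form a semilinear wave system for $\Xi$ and the coordinate map, whose Cauchy data are free. On $\{\tau=0,\ \rho>0\}$ we choose them as in Kerr. This produces data for the reduced system. They agree with $(\gh_0,\Phi_0,0)$ for $0<\rho\leq1/R$, and we extend them by these values to $\rho\leq0$.

\subsection{Energy estimates}

By the choice of $R_1$, every null geodesic of $\gh_0$ leaving $\{r\leq R_1\}$ outwards reaches $\scri$. It crosses $\scri$ transversally, since the only null geodesics tangent to $\scri$ are its generators. Modulo time translations, the null directions over $\{r=R_1\}$ and $\{r=M_0\}$ form a compact set. Hence there are $\rho_0>0$ and $L_0$ with the following property:
\begin{equation}\label{kerrexit}
\text{every geodesic issued from $K_T$ reaches $\{\rho=-2\rho_0\}$ or $\{\rho=1/M_0+\rho_0\}$ before $\tau=T+L_0$.}
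\end{equation}
We work on
$$\mathcal{U}:=\big\{0\leq\tau\leq T_1,\ -\rho_0e^{-\tau}\leq\rho\leq1/M_0\big\}.$$
The outer boundary has conormal $\dr\rho+\rho\,\dr\tau$. By \eqref{nearscri}, its squared norm is $2\rho+O(\rho^2)\leq-|\rho|$ if $\rho_0$ is small. Both lateral boundaries of $\mathcal{U}$ are therefore spacelike, and future directed causal curves can only leave through them. This remains true for any metric with $|\gh-\gh_0|\leq c_0e^{-T_1}$, where $c_0>0$ is a small constant.

\begin{Lem}\label{lemenergy}
Let $m\geq10$. If $N$ and $A$ are large enough, the reduced system has a smooth solution on $\mathcal{U}$, and for $0\leq\tau\leq T_1$,
$$E(\tau):=\|\partial^{\leq m+1}(\gh-\gh_0)(\tau)\|_{L^2}+\|\partial^{\leq m}(\Phi-\Phi_0)(\tau)\|_{L^2}+\|\partial^{\leq m}\mathbf{F}(\tau)\|_{L^2}\leq Ce^{C\tau}\epsilon ,$$
where $C$ does not depend on $T$.
\end{Lem}

\begin{proof}
The jets of the unknowns on $\{\tau=0\}$ are smooth functions of finitely many derivatives of $(\gamma,k,F_0)$. Thus $E(0)\lesssim\epsilon$ for $N$ large.

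Assume that $E\leq c\,e^{-T_1}$ with $c$ small, so that all lateral boundary terms have a good sign. The Sobolev constants of the slices are uniform in $\tau$. We subtract the equations satisfied by $(\gh_0,\Phi_0,0)$ and count derivatives.
\begin{itemize}
\item The source in \eqref{metric} is bounded in $H^m$ by $E$. This controls $\gh-\gh_0$ in $H^{m+1}$.
\item Written in components, \eqref{wave} has a source involving $\partial^{\leq1}\Phi$, $\partial^{\leq2}\gh$ and moments of $\partial^{\leq1}\mathbf{F}$. It is bounded in $H^{m-1}$ by $E$, which controls $\Phi-\Phi_0$ in $H^m$.
\item The coefficients of \eqref{transport} are bounded in $H^m$, which controls $\mathbf{F}$ in $H^m$.
\end{itemize}
The standard energy inequalities then give $E(\tau)\lesssim E(0)+\int_0^\tau E$. The same inequalities give local existence and propagation of higher regularity. Gr\"onwall's lemma yields the stated bound, and this improves our assumption if $A$ is large.
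\end{proof}

For $A$ large, $\Xi$ is so close to $\rho$ in $C^1$ that $\{\Xi=0\}$ is a graph $\rho=\psi(\tau,\omega)$ inside $\mathcal{U}$. In particular, $\{\Xi>0\}$ is connected.

\begin{Lem}\label{lemconstraints}
The set $\{\Xi>0\}$ contains the causal past of each of its points, and $(\Xi^{-2}\gh,F)$ solves \eqref{EV} there.
\end{Lem}

\begin{proof}
Let $\mathcal{V}$ be the set of points $p\in\mathcal{U}$ such that $\Xi>0$ on the compact set $J^-(p)$. It is a nonempty, relatively open past set.

We first show that $(\gh,\Phi,\mathbf{F})$ comes from a solution of \eqref{EV} on $\mathcal{V}$. Suppose that this is so on the past side of a small spacelike disc in $\mathcal{V}$, or that the disc lies in $\{\tau=0\}$. The disc then carries data for \eqref{EV}. Take their local development and put it in our gauge, with matching Cauchy data for the gauge equations. We obtain a solution of the reduced system with the same data as ours, so the two coincide near the disc. The usual continuity argument extends this to $\mathcal{V}$. In particular, \eqref{cfe} holds on $\overline{\mathcal{V}}$.

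It remains to prove that $\Xi(p)=0$ at any point $p\in\overline{\mathcal{V}}\setminus\mathcal{V}$. By connectedness, this will give $\mathcal{V}=\{\Xi>0\}$. We have $I^-(p)\subset\mathcal{V}$ and $J^-(p)\subset\overline{\mathcal{V}}$, and there is $q\in J^-(p)$ with $\Xi(q)=0$. If $q\neq p$, then $q\notin I^-(p)$, so a null geodesic runs from $q$ to $p$. Along it, $\Xi\geq0$.

At $q$, the vector $\nabla\Xi$ is null by \eqref{cfe} and future directed by \eqref{nearscri}. The derivative $\Xi'$ along the geodesic is therefore nonpositive at $q$, and so it vanishes there. The first equation of \eqref{cfe} gives $|\Xi''|\lesssim|\Xi|$ along the geodesic. Hence $\Xi\equiv0$ on it, and $\Xi(p)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{exit}}

Apply Lemma \ref{lemenergy} with $m=n+10$. By Lemma \ref{lemconstraints}, $\{\Xi>0\}$ is a development of the data.

Assume (H2). Parametrize a null geodesic of $\gh$ issued from $K_T$ by $\tau$, and compare it with the geodesic of $\gh_0$ having the same initial point in $S^\star\Sigma$. Their equations differ by $O(|\partial^{\leq1}(\gh-\gh_0)|)$. By Gr\"onwall's lemma, they stay within distance $Ce^{CT_1}\epsilon<\rho_0$ of each other as long as the first one is in $\mathcal{U}$. By \eqref{kerrexit}, it leaves $\mathcal{U}$ before $\tau=T+L_0$. Every null geodesic in $\mathcal{U}$ extends to the past up to $\{\tau=0\}$, so $f=0$ for $\tau\geq T+L_0$.

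Finally, replace $\rho$ by $\rho-\chi(\rho)\psi(\tau,\omega)$, where $\chi$ is a fixed cutoff equal to $1$ near $0$. Then $\{\Xi=0\}=\{\rho=0\}$, and $\Xi/\rho$ is smooth and equal to $1+O(e^{CT_1}\epsilon)$ in $C^n$. Since $\rho^2g=(\rho/\Xi)^2\gh$, the proposition follows for $A$ large. \hfill$\square$

\section{Gluing to Kerr along null infinity}\label{sec3}

Let $R_2$ be a large constant, to be fixed in Section \ref{sec4}, and let $L:=R_2+2$. In this section and the next, $g$ is a vacuum metric on the slab
$$\mathcal{S}:=\{-L\leq\tau\leq1,\ 0<\rho\leq1/M_0\},$$
with $\rho^2g$ smooth up to $\rho=0$ and
$$\|\rho^2g-\gh_0\|_{C^n}\leq\delta .$$
The integer $n$ is large and $\delta$ is small.

In these two sections, $(u,r,\omega)$ denote Bondi coordinates, in which
\begin{equation}\label{bondi}
g=-\frac{V}{r}e^{2\beta}\dr u^2-2e^{2\beta}\dr u\,\dr r+r^2q_{AB}(\dr\omega^A-U^A\dr u)(\dr\omega^B-U^B\dr u),\qquad \det q=\det\mathring{q}.
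\end{equation}
Here $\mathring{q}$ is the round metric. Cartesian components refer to the coordinates $(y^0,y):=(u+r,r\omega)$, and $\eta$ is the Minkowski metric of these coordinates.

The \emph{standard chart} of $g_b$ is the Bondi chart in which, on $\scri$, $u=t-r^*+R_2$ and $\omega$ is given by the outgoing Kerr angles. It is stationary and depends smoothly on $b$. It is defined for $r\geq r_1$, where $r_1$ depends only on $b_0$. We take $r_1$ so large that, for $g_{b_0}$, the region $\{-1\leq u\leq6,\ r\geq r_1\}$ lies in $\mathcal{S}$.

\begin{Pro}\label{gluing}
Let $m\in\mathbb{N}$. If $n$ is large and $\delta$ is small, there exist parameters $b=b_0+O(\delta)$, a Bondi chart for $g$, and a metric $\gt$ on $\{u\leq5,\ r\geq r_1\}$ with the following properties.
\begin{enumerate}
\item As a function of $(\tau,\rho,\omega)$, the chart $(u,1/r,\omega)$ is $O(\delta)$-close in $C^m$ to the standard chart of $g_{b_0}$.
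\item $\gt=g$ for $3\leq u\leq5$, and $\gt=g_b$, in its standard chart, for $u\leq0$.
\item $\gt^{-1}(\dr u,\dr u)=0$.
\item The Cartesian components of $r(\gt-g_b)$ and of $r^5\Ric(\gt)$ are smooth functions of $(u,1/r,\omega)$ up to $1/r=0$, of size $O(\delta)$ in $C^m$.
\end{enumerate}
\end{Pro}

\subsection{Bondi frames}

We recall the classical facts that we need.

\medskip
\noindent\emph{Bondi charts} \cite{TW,MW}. A vacuum metric with smooth conformal extension admits charts \eqref{bondi} near $\scri$. The functions $r^2\beta$, $r^2U$, $V-r$ and $r(q-\mathring{q})$ are smooth in $(u,1/r,\omega)$. The chart is determined by the restriction of $(u,\omega)$ to $\scri$, which is called a Bondi frame.

To construct it, one uniformizes a cut of $\scri$ and solves ordinary differential equations along the generators. One then follows the null geodesics orthogonal to the cuts $\{u=\mathrm{const}\}$, and defines $r$ by the determinant condition. In our case the metric of the cut is $O(\delta)$-close to $\mathring{q}$, so the uniformization follows from the implicit function theorem. All these operations are Lipschitz, with the loss of a fixed number of derivatives. Hence $g$ has a chart in which the coordinates and the functions above are $O(\delta)$-close to those of $g_{b_0}$.

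\medskip
\noindent\emph{Equations on $\scri$} \cite{NU,ANK}. Let $\sigma(u,\omega)$ be the asymptotic shear, that is, the coefficient of $1/r$ in $q$, viewed up to a constant factor as a function of spin weight $2$. Let $\Psi_j$, of spin weight $2-j$, be the leading coefficients of the Weyl scalars. Denoting $\partial_u$ by a dot, we have $\Psi_3=\eth\dot{\sbar}$ and $\Psi_4=-\ddot{\sbar}$. The mass aspect
$$\Psi:=\Psi_2+\eth^2\sbar+\sigma\dot{\sbar}$$
is real, and
\begin{equation}\label{NP}
\dot\Psi=|\dot\sigma|^2,\qquad \dot\Psi_1=-\eth\Psi_2+2\sigma\,\eth\dot{\sbar},\qquad \dot\Psi_0=-\eth\Psi_1+3\sigma\Psi_2 .
\end{equation}
In the standard chart of $g_b$, the shear vanishes, $\Psi=\Psi_2=-M$, and $\Psi_1$, $\Psi_0$ are equal to functions $\Psi_1^b$, $\Psi_0^b$ independent of $u$. Moreover $\Psi_1^b=i\,c_1M\,\eth(a\cdot\omega)$, where $c_1\neq0$ is a real constant.

\medskip
\noindent\emph{Formal solutions} \cite{NU,MW}. The function $\sigma$ is free. Suppose that it is given on an interval and agrees, on a subinterval, with the shear of a vacuum metric. Then the Taylor series in $1/r$ of that metric extends uniquely to the whole interval as a formal vacuum solution of the form \eqref{bondi}. Its coefficients are computed one after another by angular differentiations, products and integrations in $u$, starting with \eqref{NP}.

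Where $\sigma\equiv0$, we have $q=\mathring{q}+O(r^{-3})$. There, $\Psi_0$, $\Psi_1$ and $\Psi_2$ determine respectively the coefficient of $r^{-3}$ in $q$, the coefficient of $r^{-3}$ in $U$, and the constant term of $V$.

\medskip
\noindent\emph{Changes of frame} \cite{ANK,BT}. Under the supertranslation $u'=u+\alpha(\omega)$,
\begin{equation}\label{super}
\sigma'=\sigma+\eth^2\alpha,\qquad \Psi'=\Psi+\eth^2\overline{\eth}{}^2\alpha,\qquad \Psi_j'=\sum_{i=0}^{4-j}\binom{4-j}{i}(\eth\alpha)^i\,\Psi_{j+i},
\end{equation}
where the right-hand sides are evaluated at $u=u'-\alpha$. Lorentz boosts act smoothly on these data. For Kerr, a boost of small velocity $w\in\R^3$ preserves $\sigma=0$, and changes $\Psi$ by $c_2M\,w\cdot\omega+O(|w|^2)$ with $c_2\neq0$.

\subsection{Matching the data on $\scri$}

Start from the Bondi frame of $g$ constructed above. We denote by a superscript $(w,\alpha)$ the data of $g$ in the frame obtained from it by the boost $w$, followed by the supertranslation $\alpha$.

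\begin{Lem}\label{matching}
Let $j\geq10$. If $n$ is large and $\delta$ is small, there exist $b$, $w$, a smooth $\alpha$, and a smooth shear $\sigma$ on $[0,5]\times\Sp$, such that the following holds.
\begin{itemize}
\item $\sigma=0$ for $u\leq1$, and $\sigma=\sigma^{w,\alpha}$ for $u\geq2$.
\item The solution of \eqref{NP} which agrees with the data of $g$ for $u\geq2$ agrees with the data of $g_b$ for $u\leq1$.
\item $b-b_0$, $w$, $\alpha$ and $\sigma$ are $O(\delta)$, the last two in $C^{j-2}$.
\end{itemize}
\end{Lem}

\begin{proof}
Fix a smooth function $\chi(u)$ equal to $0$ near $u\leq1$ and to $1$ near $u\geq2$. Fix also real functions $\varphi_1,\varphi_2\in C_c^\infty(]1,2[)$ with
$$\int\varphi_1=1,\qquad\int\varphi_2=0,\qquad\int u\,\varphi_2=1 .$$
Our unknown is $z=(M,a,w,\alpha,B_1,B_2)$. Here $\alpha\in H^{j+2}(\Sp)$ is real with zero mean, and $B_1,B_2\in H^j(\Sp)$ have spin weight $2$. We set
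$$\sigma:=\chi\,\sigma^{w,\alpha}+\varphi_1B_1+\varphi_2B_2$$
and integrate \eqref{NP} backwards from $u=2$. This gives $\Psi_2=\Psi-\eth^2\sbar-\sigma\dot{\sbar}$ and
\begin{align*}
\Psi(u)&=\Psi^{w,\alpha}(2)-\int_u^2|\dot\sigma|^2,\\
\Psi_1(u)&=\Psi_1^{w,\alpha}(2)+\int_u^2\big(\eth\Psi_2-2\sigma\,\eth\dot{\sbar}\big),\\
\Psi_0(u)&=\Psi_0^{w,\alpha}(2)+\int_u^2\big(\eth\Psi_1-3\sigma\Psi_2\big).
\end{align*}
The data of $g_b$ solve \eqref{NP} with $\sigma=0$. It therefore suffices to find a zero of
$$G(z):=\big(\Psi(1)+M,\ \Psi_1(1)-\Psi_1^b,\ \Psi_0(1)-\Psi_0^b\big)\in H^{j-2}\times H^{j-3}\times H^{j-4}.$$
Since $H^{j-4}(\Sp)$ is an algebra and the data of $g$ are smooth, $G$ is of class $C^1$ near $z_0:=(M_0,a_0,0,0,0,0)$. On a fixed ball around $z_0$, it is $O(\delta)$-close in $C^1$ to the map $G^0$ associated with $g=g_{b_0}$. Moreover $G^0(z_0)=0$.

We claim that $\dr G^0(z_0)$ is an isomorphism. Write $\alpha=\alpha_1+\alpha_{\geq2}$ according to the degree $\ell$ of the spherical harmonics, and denote by $M'$, $a'$ the variations of $M$, $a$. The differential is triangular, with the following diagonal blocks.
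\begin{itemize}
\item Its first component is
$$M'+c_2M_0\,w\cdot\omega+\eth^2\overline{\eth}{}^2\alpha_{\geq2}.$$
The three terms account for $\ell=0$, $\ell=1$ and $\ell\geq2$. This is an isomorphism from the variables $(M',w,\alpha_{\geq2})$ onto the real functions in $H^{j-2}$.
\item Up to terms in these variables, its second component is
$$-3M_0\,\eth\alpha_1-i\,c_1M_0\,\eth(a'\cdot\omega)-\eth^3\overline{B}_1 .$$
We used \eqref{super}, $\eth^2\alpha_1=0$ and $\int\varphi_2=0$. The first two terms parametrize the harmonics of spin weight $1$ with $\ell=1$. The operator $\eth^3$ is an isomorphism from spin weight $-2$ onto the part $\ell\geq2$ of spin weight $1$.
\item Up to terms in all the preceding variables, its third component is
$$-\Big(\int_1^2(u-1)\varphi_2\,\dr u\Big)\eth^4\overline{B}_2+3M_0\Big(\int\varphi_2\Big)B_2=-\eth^4\overline{B}_2 .$$
The operator $\eth^4$ is an isomorphism from spin weight $-2$ onto spin weight $2$.
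\end{itemize}
This proves the claim. The inverse function theorem provides a zero $z$ of $G$ with $\|z-z_0\|\lesssim\delta$.

It remains to show that $z$ is smooth. Assume that $(\alpha,B_1,B_2)\in H^{i+2}\times H^i\times H^i$ for some $i\geq j$. Then $\sigma$ and $\dot\sigma$ belong to $H^i$. By \eqref{super}, the first equation gives $\eth^2\overline{\eth}{}^2\alpha\in H^i$. Hence $\alpha\in H^{i+4}$, $\sigma^{w,\alpha}\in H^{i+2}$ and $\Psi(u)\in H^i$.

In the second equation, every term other than $\eth^3\overline{B}_1$ now lies in $H^{i-1}$, so $B_1\in H^{i+2}$. In the third, every term other than $\eth^4\overline{B}_2$ lies in $H^{i-2}$, so $B_2\in H^{i+2}$. We conclude by induction.
\end{proof}

\subsection{Proof of Proposition \ref{gluing}}

Apply Lemma \ref{matching} with $j$ large compared to $m$, and use the Bondi chart of $g$ associated with the frame $(w,\alpha)$. This gives the first property.

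Consider the formal vacuum solution on $0\leq u\leq5$ with shear $\sigma$ which extends the Taylor series of $g$ on $u\geq2$. Let $e$ be the Taylor polynomial of degree $6$, in $1/r$ and in Cartesian components, of its difference with $g_b$. Its coefficients are $O(\delta)$, because they depend in a Lipschitz way on the data and vanish when $g=g_{b_0}$.

Let $\chi_1(u)$ and $\chi_2(u)$ be cutoffs increasing from $0$ to $1$ inside $]0,1[$ and $]2,3[$ respectively. We define
$$\gt:=(1-\chi_2)(g_b+\chi_1e)+\chi_2\,g .$$
The second property is clear. The linear conditions $\gt(\partial_r,\partial_r)=\gt(\partial_r,\partial_A)=0$ hold, and they give the third. The stated bound on $r(\gt-g_b)$ holds by construction.

The Cartesian derivatives $\partial_{y^\mu}$ are smooth vector fields in $(u,1/r,\omega)$. Since $\Ric(g_b)=0$, the components of $\Ric(\gt)$ are smooth in these variables and of size $O(\delta)$ in $C^{m+5}$. By Taylor's formula, it only remains to check that $\Ric(\gt)=O(r^{-5})$.

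For $u\geq1$, $\gt$ agrees with the formal vacuum solution up to $O(r^{-7})$, and there is nothing to prove.

For $0\leq u\leq1$, the formal solution has the same $\sigma$, $\Psi_0$, $\Psi_1$, $\Psi_2$ as $g_b$. Denote by $[\,\cdot\,]$ the difference between its coefficients in \eqref{bondi} and those of $g_b$. Then $[q]=O(r^{-4})$, and the coefficient of $r^{-3}$ in $[U]$ and the constant term of $[V]$ vanish. The hypersurface equations \cite{MW} read
\begin{align*}
\partial_r\beta&=\tfrac{r}{16}|\partial_rq|_q^2,\\
\partial_r\big(r^4e^{-2\beta}q_{AB}\partial_rU^B\big)&=2r^4\partial_r(r^{-2}D_A\beta)-r^2q^{EF}D_E\partial_rq_{AF},\\
2e^{-2\beta}\partial_rV&=\mathrm{Scal}(q)+r^{-2}e^{-2\beta}D_A\partial_r(r^4U^A)-2D^AD_A\beta-2|D\beta|_q^2-\tfrac12r^4e^{-4\beta}|\partial_rU|_q^2,
\end{align*}
where $D$ is the connection of $q$. They give, in this order, $[\beta]=O(r^{-5})$, $[U]=O(r^{-5})$ and $[V]=O(r^{-3})$. Using also $\det q=\det\mathring{q}$, we obtain in Cartesian components
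\begin{equation}\label{good}
e=O(r^{-4}),\qquad e(\partial_r,\cdot)=O(r^{-5}),\qquad \mathrm{tr}_\eta\,e=O(r^{-5}).
\end{equation}
In $\Ric(g_b+\chi_1e)$, each derivative other than $\partial_u$ gains a factor $1/r$, as does each factor $g_b-\eta$. Let $l=\dr u$, whose $\eta$-dual is the null vector $-\partial_r$, and let $e''=\partial_u^2(\chi_1e)$. Then
$$2\Ric(\gt)_{\mu\nu}=l_\mu l^\alpha e''_{\alpha\nu}+l_\nu l^\alpha e''_{\alpha\mu}-l_\mu l_\nu\,\mathrm{tr}_\eta\,e''+O(r^{-5}).$$
This is $O(r^{-5})$ by \eqref{good}. \hfill$\square$

\section{Backward weighted energy estimates}\label{sec4}

We now correct $\gt$ to an exact vacuum metric on
$$\D:=\big\{u\leq5,\ u+\tfrac32r\geq R_2\big\}.$$
The function $s:=u+\frac74r=y^0+\frac34r$ is a uniformly timelike function for $\eta$. The past boundary $\{y^0+r/2=R_2\}$ of $\D$ is uniformly spacelike. On $\D$, we have
$$s\sim r\gtrsim R_2,\qquad |u|\lesssim r,$$
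and the sets $\D\cap\{s\leq S\}$ are compact.

Let $Z$ denote any of the translations, rotations, boosts and the scaling vector field of the coordinates $(y^0,y)$. We write $\phi=O_Z(W)$ if $|Z^I\phi|\lesssim_IW$ for every multi-index $I$. On $\D$, the fields $Z$ on one hand, and $\langle u\rangle\partial_u$, $r\partial_r$ and the rotations on the other, are combinations of each other with coefficients $O_Z(1)$.

\begin{Pro}\label{backward}
Let $m_0\geq12$. There exists $R_2$, depending only on $b_0$ and $m_0$, with the following property. Let $\gt$ be given by Proposition \ref{gluing} with $m=m_0+2$ and $\delta$ small. Then there is a smooth symmetric tensor $h$ on $\D$ such that
$$\Ric(\gt+h)=0,\qquad h=0\ \text{ for } u\geq3,\qquad h=O_Z(r^{-13/4}).$$
Moreover, $|Z^Ih|\lesssim\delta\,r^{-13/4}$ for $|I|\leq m_0-3$.
\end{Pro}

\subsection{Preparatory results}

Let $g'=\gt+h$ and $\Upsilon_\mu:=g'_{\mu\nu}g'^{\alpha\beta}\big(\Gamma(g')-\Gamma(\gt)\big)^\nu_{\alpha\beta}$. In Cartesian components, the reduced equation $\Ric(g')_{\mu\nu}=\nabla'_{(\mu}\Upsilon_{\nu)}$ takes the form
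\begin{equation}\label{reduced}
Ph=2\Ric(\gt)+a_1\cdot\partial h+a_0\cdot h+Q(\partial h,\partial h),\qquad P:=g'^{\alpha\beta}\partial_\alpha\partial_\beta .
\end{equation}
Here $a_1$ is linear in $\partial\gt$, and $a_0$ is linear in $\partial^2\gt$ and $\partial\gt\,\partial\gt$. Their coefficients, and those of the quadratic form $Q$, are smooth functions of $(\gt,h)$.

Let $\mathbf{1}$ be the indicator function of $\{0\leq u\leq5\}$. Since $g_b$ is stationary, Proposition \ref{gluing} gives
\begin{equation}\label{coeff}
|\partial\gt|\lesssim\delta r^{-1}\mathbf{1}+r^{-2},\qquad|\partial^2\gt|\lesssim\delta r^{-1}\mathbf{1}+r^{-3}.
\end{equation}
The same bounds hold after applying $Z^I$. If $|I|>m_0$, $\delta$ has to be replaced by a constant depending on $I$ and $\gt$. We fix $p:=11/2$ and introduce
$$|\phi|_*:=|\partial\phi|+r^{-1}|\phi|+\mathbf{1}|\phi|,\qquad \|\phi\|_S^2:=\int_{\D\cap\{s\geq S\}}s^{p-1}|\phi|_*^2\,\dr y^0\dr y .$$

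\begin{Lem}\label{linear}
Assume that $R_2$ is large, $\delta$ is small, and $|h|+|\partial h|\leq\delta^{1/2}r^{-3}$ on $\D\cap\{s\geq S\}$. If $\phi$ vanishes for $u\geq3$ and for large $s$, then
$$\|\phi\|_S^2\lesssim\int_{\D\cap\{s\geq S\}}s^{p+1}|P\phi|^2\,\dr y^0\dr y .$$
The constant depends only on $b_0$.
\end{Lem}

\begin{proof}
Apply the divergence theorem to the energy current of $\phi$ for the metric $g'$, with multiplier $s^p\partial_{y^0}$. The only nonzero boundary terms lie on spacelike past boundaries, and they have a good sign. Since $\dr s$ is uniformly timelike and the weight increases towards the future, we get
$$\int s^{p-1}|\partial\phi|^2\lesssim\int s^p\big(|P\phi||\partial\phi|+|\partial g'||\partial\phi|^2\big).$$
By \eqref{coeff}, $s|\partial g'|\lesssim\delta^{1/2}+R_2^{-1}$, so the last term is absorbed. We apply the Cauchy--Schwarz inequality to the first one.

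To recover the zeroth order terms, integrate $\partial_{y^0}\phi$ from $u=3$ along the lines of constant $y$. These lines have length $O(r)$ in $\D$, they have bounded length in $\{0\leq u\leq5\}$, and $s\sim r$ on them. Poincar\'e's inequality gives the result.
\end{proof}

\begin{Lem}\label{sobolev}
If $\phi$ vanishes for $u\geq3$, then on $\D\cap\{s\geq S\}$,
$$|\phi|\lesssim r^{-13/4}\sum_{|I|\leq3}\|Z^I\phi\|_S .$$
\end{Lem}

\begin{proof}
Extend $\phi$ by zero to $u\geq5$. For a point of $\D\cap\{s\geq S\}$, consider the box $[u,u+\langle u\rangle/2]\times[r,2r]\times\Sp$. On it, $s$ and $u+\frac32r$ are at least as large as at that point, and its volume is comparable to $\langle u\rangle r^3$. The rescaled Sobolev inequality on this box gives
$$|\partial\phi|\lesssim\langle u\rangle^{-1/2}r^{-(p+2)/2}\sum_{|I|\leq3}\|Z^I\phi\|_S .$$
Integrating in $u$ from $u=3$ and using $|u|\lesssim r$, we obtain the factor $r^{-(p+1)/2}=r^{-13/4}$.
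\end{proof}

In the next estimate, the constant in front of the only borderline top order term does not depend on the number of derivatives. This will give the same decay rate at all orders.

\begin{Lem}\label{commute}
Let $h$ solve \eqref{reduced} and satisfy the assumption of Lemma \ref{linear}. Assume that $|Z^Jh|\lesssim r^{-3}$ for $|J|\leq j/2+2$. Then, for $|I|=j$,
$$|PZ^Ih|\leq\frac{C\delta}{r}|Z^Ih|_*+\frac{C_j}{r^2}\sum_{|J|\leq j}|Z^Jh|_*+\frac{C_j}{r}\sum_{|J|<j}|Z^Jh|_*+C_j\sum_{|J|\leq j}|Z^J\Ric(\gt)|,$$
where $C$ does not depend on $j$.
\end{Lem}

\begin{proof}
The tensor $H:=\gt^{-1}-\eta^{-1}$ is $O_Z(r^{-1})$ and satisfies $H(\dr u,\dr u)=0$. Each of its terms therefore contains a factor tangent to the cones $\{u=\mathrm{const}\}$. The unit tangent directions $\partial_r$ and $r^{-1}\partial_A$ are combinations of the fields $Z$ with coefficients $O_Z(r^{-1})$. Consequently,
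$$H^{\alpha\beta}\partial_\alpha\partial_\beta=\sum_{|J|\leq1}O_Z(r^{-2})\,\partial Z^J .$$
We have $\Box_\eta Z=(Z+c_Z)\Box_\eta$ with $c_Z$ constant. Apply the corresponding product of the operators $Z+c_Z$ to \eqref{reduced}. We obtain three kinds of terms besides the source.
\begin{itemize}
\item The commutator with $H^{\alpha\beta}\partial_\alpha\partial_\beta$ is bounded by the second term in the statement.
\item The terms $a_1\cdot\partial Z^Ih+a_0\cdot Z^Ih$ are bounded by $C(\delta r^{-1}+r^{-2})|Z^Ih|_*$, according to \eqref{coeff}. The other terms which are linear in $h$ contain fewer than $j$ vector fields acting on $h$, and are bounded by the third term.
\item The remaining terms are at least quadratic in $h$. In each of them, one factor carries at most $j$ vector fields and one derivative $\partial$, and the others are $O(r^{-3})$. They are bounded by $r^{-3}(|\partial Z^Jh|+|Z^Jh|)\lesssim r^{-2}|Z^Jh|_*$ with $|J|\leq j$. \qedhere
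\end{itemize}
\end{proof}

\subsection{Proof of Proposition \ref{backward}}

Let $\zeta$ be a cutoff equal to $1$ on $]-\infty,1]$ and to $0$ on $[2,\infty[$. For $S'$ large, replace $\Ric(\gt)$ by $\zeta(s/S')\Ric(\gt)$ in \eqref{reduced}. We solve this equation backwards in $s$, with $h=0$ for $s\geq2S'$. No condition is needed on the past boundary of $\D$, which is spacelike. The source vanishes for $u\geq3$, and the level sets of $u$ are null for $\gt$. By finite speed of propagation, $h=0$ for $u\geq3$.

\medskip
\noindent\emph{Uniform bounds.} The source is $O_Z(r^{-5})$ and is supported in $\{0\leq u\leq3\}$. Since $\int^\infty r^{p+1-10}r^2\dr r=\int^\infty r^{-3/2}\dr r<\infty$, the quantities
$$\Theta_j^2:=\sum_{|J|\leq j}\int_{\D}s^{p+1}\big|Z^J\big(\zeta(s/S')\Ric(\gt)\big)\big|^2$$
are bounded uniformly in $S'$. Moreover $\Theta_{m_0}\lesssim\delta$.

Set $N_j(S)^2:=\sum_{|I|=j}\|Z^Ih\|_S^2$, and assume that $|Z^Jh|\leq\delta^{1/2}r^{-3}$ for $|J|\leq m_0/2+2$ and $s\geq S$. By Lemmas \ref{linear} and \ref{commute}, for $j\leq m_0$,
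\begin{equation}\label{hier}
N_j(S)\leq\Big(C\delta+\frac{C_j}{\max(S,R_2)}\Big)N_j(S)+C_j\sum_{i<j}N_i(S)+C_j\Theta_j .
\end{equation}
We choose $R_2$ so large, and then $\delta$ so small, that the first term can be absorbed for all $j\leq m_0$. By induction, $N_j(S)\lesssim\delta$ for $j\leq m_0$. Lemma \ref{sobolev} then gives $|Z^Ih|\lesssim\delta r^{-13/4}$ for $|I|\leq m_0-3$. As $m_0/2+2\leq m_0-3$, this improves our assumption. The solution therefore exists on all of $\D$.

For $j>m_0$, we argue by induction. The pointwise bounds required in Lemma \ref{commute} follow from the lower order estimates, because $j/2+2\leq j-4$. So \eqref{hier} still holds, and its first term can be absorbed for $S\geq S_j$, with $S_j$ independent of $S'$. On the compact set $\D\cap\{s\leq S_j+1\}$, we use the standard propagation of regularity. Thus every $N_j$ is bounded uniformly in $S'$.

Letting $S'\to\infty$ along a subsequence, we obtain a smooth solution of \eqref{reduced} on $\D$. It satisfies the stated pointwise bounds, and $\|Z^Ih\|_0<\infty$ for all $I$.

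\medskip
\noindent\emph{The gauge condition.} The contracted Bianchi identity gives $\Box_{g'}\Upsilon_\mu+\Ric(g')_\mu{}^\nu\Upsilon_\nu=0$. By \eqref{coeff} and the bounds on $h$,
$$|P\Upsilon|\lesssim(\delta r^{-1}+r^{-2})|\Upsilon|_* .$$
Moreover $\Upsilon=0$ for $u\geq3$, and $\|\Upsilon\|_0<\infty$. The commutator $[P,\zeta(s/S')]\Upsilon$ is $O(r^{-1}|\Upsilon|_*)$ and is supported in $\{s\geq S'\}$. Lemma \ref{linear}, applied to $\zeta(s/S')\Upsilon$, then yields
$$\|\zeta(s/S')\Upsilon\|_0\lesssim(\delta+R_2^{-1})\|\Upsilon\|_0+\|\Upsilon\|_{S'} .$$
The last term tends to $0$ as $S'\to\infty$. For $R_2$ large and $\delta$ small, we conclude that $\Upsilon=0$. Hence $\Ric(g')=0$. \hfill$\square$

\section{Proof of Theorem \ref{theorem}}\label{sec5}

We choose the constants in the following order. Let $d$ be given by Theorem \ref{Hintz}, and let $m_0:=d+12$. Proposition \ref{backward} determines $R_2$, and hence $L$. Proposition \ref{gluing} determines $n$, and Proposition \ref{exit} determines $N$ and $A$. We increase $A$ so that $\delta:=\epsilon^{1/2}$ is as small as needed.

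After a time translation, the part $\{T+L_0\leq\tau\leq T_1\}$ of the solution is a vacuum metric on $\mathcal{S}$ which satisfies the assumptions of Section \ref{sec3}. Let $\mathcal{H}$ be the hypersurface $\{\tau=0\}$ of this slab. The first assertion of the theorem then follows from Proposition \ref{exit}.

\subsection{Construction of the vacuum data}

In this section, $(t,x)$ are again Kerr coordinates. The points of $\mathcal{S}$ with $t\geq-1$ and $u\leq5$ belong to $\D$, provided that $R_2$ is large. There we replace $g$ by $g'=\gt+h$, which changes nothing for $u\geq3$, and we attach the rest of $\D$. We obtain a vacuum spacetime containing $\mathcal{H}$. It is isometric to the original solution near $\mathcal{H}$, and its metric is $g_b+h$ for $u\leq0$.

Let $b=(M,a)$ be the parameters given by Proposition \ref{gluing}, and let $\lambda:=M_0/M=1+O(\delta)$. We define an embedding $\iota$ of $\Sigma$ into this spacetime as follows. In the case distinction, $u$ is the standard Bondi time of the point $(0,x)$ for $g_{b_0}$.
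\begin{itemize}
\item If $r\leq R_2/2$ or $u\geq9/2$, then $\iota(x)$ is the point $(0,x)$ of $\mathcal{S}$.
\item If $u\leq7/2$, then $\iota(x)$ is the image of the Boyer--Lindquist point $(0,x/\lambda)$ under the standard chart of $g_b$. It lies in $\D$.
\item In the remaining compact annulus, these two maps are $O(\delta)$-close, and we interpolate between them.
\end{itemize}
The hypersurface $\Sigma':=\iota(\Sigma)$ is spacelike. It coincides with $\mathcal{H}$ for $r\leq R_1$, and lies in the past of $\mathcal{H}$ elsewhere. Let $(\gamma',k')$ be the induced vacuum data.

\begin{Lem}\label{data}
The data $(\lambda^2\gamma',\lambda k')$ satisfy the hypotheses of Theorem \ref{Hintz}.
\end{Lem}

\begin{proof}
On any fixed compact set, they are $O(\delta)$-close to $(\gamma_{b_0},k_{b_0})$ in $C^d$.

For large $r$, they are the data of the Kerr metric with parameters $(M_0,\lambda a)$, plus the contribution of $h$. On $\Sigma'$ we have $y=x/\lambda+O(1)$ and $y^0=O(\log r)$, with the corresponding symbol estimates. In particular $|u|\sim r$, so that the fields $Z$ control $r\partial$. By Proposition \ref{backward}, $h$ contributes $O(r^{-13/4})$ to the metric and $O(r^{-17/4})$ to the second fundamental form. These bounds hold for all $r\partial_x$ derivatives, with constants $O(\delta)$ up to order $d$. Since $13/4>3+1/8$, these terms are admissible remainders.

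Finally, the Kerr data with parameters $(M_0,\lambda a)$ and $(M_0,a_0)$ are smooth in $1/r$ and have the same mass. Their metrics differ by $O(r^{-2})$ and their second fundamental forms by $O(r^{-3})$. Both differences are $O(|\lambda a-a_0|)=O(\delta)$ as smooth functions of $(1/r,\omega)$. A Taylor expansion gives the required form.
\end{proof}

\subsection{The future of $\mathcal{H}$}

Let $\mathcal{M}'$ be the maximal future development of $(\gamma',k')$, and let $\mathcal{W}$ be the closed region between $\Sigma'$ and $\mathcal{H}$.

\begin{Lem}\label{causal}
The region $\mathcal{W}$ embeds in $\mathcal{M}'$, and $\mathcal{M}'=\mathcal{W}\cup D^+(\mathcal{H})$. Moreover, $D^+(\mathcal{H})$ contains the causal future of each of its points.
\end{Lem}

\begin{proof}
On $\mathcal{W}$, the metric is close to $g_{b_0}$ for bounded $r$, and equals $\eta+O(1/r)$ in Bondi coordinates for large $r$. Hence the Kerr time $t$, transported by the standard chart where necessary, is a time function on $\mathcal{W}$. For large $r$, so is $s$, whose sublevel sets in $\mathcal{W}$ are compact. A past directed causal curve in $\mathcal{W}$ thus stays in a compact set and must reach $\Sigma'$. So $\mathcal{W}$ is a development of $\Sigma'$ and embeds in $\mathcal{M}'$.

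Consider now a future directed causal curve in $\mathcal{M}'$ issued from $\Sigma'$. Suppose that it tends to infinity within $\mathcal{W}$. Following $-\partial_{y^0}$ from its points, we see that its causal past meets $\Sigma'$ in an unbounded set. By global hyperbolicity, it then has no endpoint in $\mathcal{M}'$. A causal curve can therefore leave $\mathcal{W}$ only by crossing the spacelike hypersurface $\mathcal{H}$, which cannot be crossed in the other direction. Both assertions follow.
\end{proof}

Since $f=0$ near $\mathcal{H}$, we may attach the vacuum spacetime $D^+(\mathcal{H})\subset\mathcal{M}'$ to the part of the original solution lying in the past of $\mathcal{H}$. By local uniqueness, the result is a smooth development of the original data, so it embeds in $\mathcal{M}$. Together with Lemma \ref{data}, this proves the second assertion of the theorem.

We turn to the third. By Theorem \ref{Hintz} and a rescaling, $\mathcal{M}'$ contains, for large $t$, a region $\{r\geq r_\flat\}$ on which \eqref{decay} holds. Here $r_\flat=M_0/\lambda$, and $b$ now denotes the final parameters. We have to show that the late part of this region lies in $D^+(\mathcal{H})$.

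Fix $\theta<1$ and a point $x_0$ with $|x_0|$ large. For large $t$, the curve $c(t)=(t,x_0)$ is timelike and has infinite length. The Kretschmann scalar along $c$ tends to that of $g_b$ at $x_0$, which is nonzero. If $c$ stayed in $\mathcal{W}$, it would leave every compact set. This is impossible, because the curvature is $O(1/r)$ in $\mathcal{W}$. By Lemma \ref{causal}, $c(t_1)\in D^+(\mathcal{H})$ for all large $t_1$.

Now $g-g_b\to0$ uniformly as $t\to\infty$. Take $|x_0|$ so large that curves of Euclidean speed at most $(1+\theta)/2$ in $\{r\geq|x_0|\}$ are uniformly timelike for $g_b$. For $t$ large, such curves join $c(t_1)$ to every point with $|x_0|\leq r\leq\theta t$. The points with $r_\flat\leq r\leq|x_0|$ are reached from $c$ by uniformly $g_b$-timelike curves of bounded duration. For $t_1$ large, all these curves are timelike for $g$. Hence, for some $t_\theta$,
$$\{t\geq t_\theta,\ r_\flat\leq r\leq\theta t\}\subset I^+(c(t_1))\subset D^+(\mathcal{H})\subset\mathcal{M}.$$
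This concludes the proof of Theorem \ref{theorem}. \hfill$\square$

\appendix

\section{The measure of the excluded set}

We prove Corollary \ref{cor}. It suffices to show that the complement of $K_T$ over $\{r\leq R\}$ has measure $O(e^{-cT})$ for some $c>0$. One then takes this complement for $\mathcal{B}_\epsilon$, with $1+T=A^{-1}\log(1/\epsilon)$.

Let $\mathcal{Z}$ be the compact set of null directions of $g_{b_0}$ over $\{M_0\leq r\leq R_1\}$, modulo time translations. We parametrize the geodesic flow by $t$ and use its known structure \cite{Va,Dy}.
\begin{itemize}
\item The set $\mathcal{R}$ of generators of the event horizon is a source. Near it, the distance to $\mathcal{R}$ grows exponentially.
\item The set $\Gamma$ of bound photon orbits is normally hyperbolic. Near it, its stable manifold is a smooth hypersurface, and the distance to this hypersurface grows exponentially.
\item An orbit which stays in $\mathcal{Z}$ for all times either lies in $\mathcal{R}\cup\Gamma$ or runs from $\mathcal{R}$ to $\Gamma$.
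\end{itemize}
Fix a small backward invariant neighborhood of $\mathcal{R}$ and a small neighborhood of $\Gamma$. By compactness, up to pieces of bounded total duration, an orbit segment in $\mathcal{Z}$ consists of an initial passage through the first neighborhood, followed by a single passage through the second.

Let $\nu>0$ be small, and consider an orbit staying in $\mathcal{Z}$ up to time $T$. If its first passage lasts longer than $\nu T$, it starts within distance $O(e^{-c'\nu T})$ of $\mathcal{R}$, for a constant $c'>0$. Otherwise, at time $\nu T+O(1)$, it lies within distance $O(e^{-c'(1-\nu)T})$ of the local stable manifold of $\Gamma$. Up to that time, the flow distorts volumes by a factor $O(e^{C\nu T})$. The initial points of all these orbits thus form a set of measure
$$O\big(e^{-c'\nu T}+e^{(C\nu-c'(1-\nu))T}\big),$$
which is exponentially small if $\nu$ is small enough. \hfill$\square$

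\end{document}
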